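\documentclass[leqno,10pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Fibres and Two-dimensional Images of Fano Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fano manifolds, Fano fibrations, log canonical thresholds, del Pezzo surfaces}

\begin{abstract}
The image of a Fano manifold under a contraction need not be Fano. We prove that if the image is a smooth surface then it is a del Pezzo surface, whatever the dimension of the source. We deduce this from a result about fibres: when a Fano manifold of any dimension is fibred over a curve, every fibre has log canonical threshold one, and so is reduced and semi-log canonical. Examples show that the result about fibres is sharp, and that it fails over the projective plane.
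\end{abstract}

\maketitle

\section{Introduction}

This paper concerns contractions of complex Fano manifolds onto curves and surfaces. We prove that every fibre of a contraction onto a curve is reduced and semi-log canonical (Theorem~\ref{thm:fibres}). We then determine the smooth surfaces onto which some Fano manifold can be contracted: they are precisely the del Pezzo surfaces (Theorem~\ref{thm:surfaces}). Neither result restricts the dimension or the Picard rank of the Fano manifold.

The second result answers, for smooth surfaces, the question of when the image of a Fano manifold is Fano. Koll\'ar--Miyaoka--Mori showed that this is so for smooth morphisms~\cite{KMM}; see~\cite{Ejiri} for morphisms with mildly singular fibres. An arbitrary contraction has an image of Fano type~\cite{PS,FG}, but Wi\'sniewski found a Fano conic bundle over a manifold that is not Fano~\cite{Wis}, and Romano found one over a manifold that is not even weak Fano~\cite{Romano}. For a contraction onto a surface $S$, Casagrande proved that $S$ is del Pezzo if the contraction is quasi-elementary~\cite{Cas08}. She also proved that $S$ always has Picard rank at most~$9$, and that a large Picard rank forces the source to be a product~\cite{Cas12}. These results leave open, for example, whether a Fano manifold can be contracted onto a Hirzebruch surface $\FF_k$ with $k\geq 2$. As far as we know this had not been decided.

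The obstacle is the discriminant in the canonical bundle formula, which measures the singularities of the fibres. For Fano fibrations these singularities are controlled by the conjecture of Shokurov and McKernan, now a theorem of Birkar~\cite{Birkar}, which bounds the log canonical thresholds of fibres below by a constant that depends on the relative dimension. Our first result says that for a Fano manifold over a curve the threshold takes the largest possible value, one, in every dimension. This is a global phenomenon: there are Fano fibrations over $\PP^1$ with smooth total space and non-reduced fibres.

The proof plays two facts against each other. In \S\ref{sec:sections} we show that the sections of minimal degree sweep out a divisor, or everything, and so there is a horizontal divisor along which the fibration is smooth. In \S\ref{sec:nklt} we show that the locus where a fibre fails to be log canonical must meet every horizontal divisor. The first step is a standard use of Mori's deformation theory of rational curves. The second combines Koll\'ar's torsion-freeness theorem with a device taken from Casagrande's work on the Lefschetz defect~\cite{Cas12}, namely a minimal model program in which every extremal ray is negative on the canonical class and positive on a chosen prime divisor.

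\section{Fano fibrations}\label{sec:fibrations}

We work over $\C$, and follow~\cite{KM} for the singularities of pairs. A \emph{contraction} is a surjective morphism with connected fibres between normal projective varieties. A \emph{Fano manifold} is a smooth connected projective variety $X$ with $-K_X$ ample. Fano manifolds are rationally connected~\cite{Campana,KMM}, so the only curve onto which they can be contracted is $\PP^1$.

\subsection{Sections and fibres}

\begin{mydef}
A \emph{Fano fibration} is a contraction $f\colon X\to\PP^1$ such that $X$ is smooth and $-K_X$ is $f$-ample. The \emph{degree} of a section $\sigma\subset X$ of $f$ is $-K_X\cdot\sigma$. A prime divisor on $X$ is \emph{horizontal} if it dominates $\PP^1$.
\end{mydef}

The general fibre of a Fano fibration is a Fano manifold, so sections exist by the theorem of Graber--Harris--Starr~\cite{GHS}. If $X$ is itself Fano then every section has positive degree. This is the only consequence of the global ampleness of $-K_X$ that we will use.

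Fibres are always taken scheme-theoretically. Let $F$ be a fibre of $f$, and let $c$ be a rational number with $0<c<1$. Write $\Nklt(X,cF)$ for the closed subset of $F$ where the pair $(X,cF)$ is not klt. This is the zero set of the multiplier ideal $\cJ(cF)$; see~\cite[Chapter~9]{Laz}. It contains no point at which $f$ is smooth. The pair $(X,F)$ is log canonical if and only if $\Nklt(X,cF)$ is empty for all such~$c$. In that case $F$ is reduced and, by adjunction, semi-log canonical~\cite[Theorem~4.9]{Kol13}.

\begin{eg}\label{eg:cone}
Let $n\geq 3$. Consider the pencil in $\PP^n$ spanned by a general hypersurface of degree $n$ and the cone over a smooth hypersurface of degree $n$ in $\PP^{n-1}$. The base locus is smooth. Blowing it up gives a contraction $X\to\PP^1$ with $-K_X=H+F$, where $H$ is the pullback of the hyperplane class. Thus $X$ is Fano. The cone occurs as a fibre, and it is log canonical but not klt.
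\end{eg}

\subsection{A double blow-up}\label{sec:double}

Our other examples come from the following construction. Let $M$ be a smooth projective variety, and let $s$, $y_1$, $y_2$ be sections of line bundles on $M$ whose zero loci are smooth and meet transversally in a connected subvariety of codimension three. Blow up this subvariety. Then blow up the intersection of the exceptional divisor with the strict transform of $\{s=0\}$, and call the result $X$. Write $E$ for the total transform on $X$ of the first exceptional divisor, and $W$ for the second exceptional divisor. We have
\[
K_X=K_M+2E+W.
\]
After the first blow-up we can write locally $s=es'$ and $y_i=ey_i'$, where $e$ defines the exceptional divisor and $s',y_1',y_2'$ have no common zero. The ideal generated by $s'$ and the $ey_i'y_j'$ is therefore $(s',e)$, and so
\begin{equation}\label{eq:ideals}
(s,y_1,y_2)\,\cO_X=\cO_X(-E),\qquad (s,y_1^2,y_1y_2,y_2^2)\,\cO_X=\cO_X(-E-W).
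\end{equation}
Note that $s$ vanishes to order two along $W$.

\begin{eg}\label{eg:plane}
Take $M=\PP^2\times\PP^3$, with hyperplane classes $H$ and $L$. Let $s$ be a coordinate on $\PP^2$ and let $y_1,y_2$ be coordinates on $\PP^3$. By \eqref{eq:ideals} the classes $H+L-E$ and $H+2L-E-W$ are base point free, and
\[
-K_X=H+L+(H+L-E)+(H+2L-E-W).
\]
The four summands are nef and form a basis of the Picard group, so $X$ is a Fano fivefold by Kleiman's criterion. The contraction $X\to\PP^2$ has a component of multiplicity two over the line $\{s=0\}$.

Let $X_\ell$ be the preimage of a general line $\ell\subset\PP^2$. Then $X_\ell\to\ell$ is a Fano fibration with a non-reduced fibre. Since $-K_{X_\ell}=(-K_X-H)|_{X_\ell}$, all of its sections have non-negative degree.
\end{eg}

\section{Sections of minimal degree}\label{sec:sections}

A fibration with smooth total space is smooth at every point of a section. In this section we show that, when all sections have positive degree, there are enough of them to fill out a divisor.

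\begin{prop}\label{prop:divisor}
Let $f\colon X\to\PP^1$ be a Fano fibration with $n=\dim X\geq 2$, and suppose that every section of $f$ has positive degree. Then there is a horizontal prime divisor $E\subset X$ such that $f$ is smooth at every point of $E$.
\end{prop}

\begin{proof}
Choose a section $\sigma_0$ of minimal degree $a\geq 1$. Let $V$ be an irreducible component of the Hilbert scheme of $X$ that contains $[\sigma_0]$, with its reduced structure. It is a projective variety. The normal bundle $N$ of $\sigma_0$ has rank $n-1$ and degree $a-2$, so by~\cite[Theorem~I.2.8 and Proposition~I.2.14]{Kol96}
\[
\dim V\geq h^0(N)-h^1(N)=a+n-3\geq n-2.
\]

We claim that every point of $V$ corresponds to a section. Let $\Sigma$ be the subscheme given by such a point. The cycle of $\Sigma$ has intersection number one with a fibre. It therefore has the form $\sigma+\Gamma$, where $\sigma$ is a section and $\Gamma$ is an effective cycle contained in fibres. Now
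\[
a=-K_X\cdot\sigma-K_X\cdot\Gamma .
\]
The first term is at least $a$, and $-K_X$ is $f$-ample, so $\Gamma=0$. The ideal of $\sigma$ in $\Sigma$ thus has finite length. This length is $\chi(\cO_\Sigma)-\chi(\cO_\sigma)=1-1=0$, and the claim follows.

The universal family over $V$ is therefore isomorphic to $V\times\PP^1$, and we obtain a morphism
\[
\ev\colon V\times\PP^1\to X
\]
over $\PP^1$. Let us check that $\ev$ is finite. A curve contracted by $\ev$ has the form $B\times\{t\}$ with $B\subset V$. The pullback of an ample divisor on $X$ has the same degree on $B\times\{t'\}$ for all $t'\in\PP^1$, so all of these curves are contracted. But then the sections parametrised by $B$ all coincide, which is impossible in the Hilbert scheme.

The image of $\ev$ is consequently irreducible of dimension at least $n-1$. Each of its points lies on a section, so $f$ is smooth there. If the image has dimension $n-1$, take it to be $E$. Otherwise $f$ is smooth everywhere, and any horizontal prime divisor will do.
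\end{proof}

\section{The non-klt locus of a fibre}\label{sec:nklt}

We now show that, in any Fano fibration, a non-empty locus $\Nklt(X,cF)$ meets every horizontal divisor. The degrees of sections play no part here. We first study a single $K$-negative contraction, and then use the minimal model program to produce one.

\subsection{A single contraction}

We will need Koll\'ar's torsion-freeness theorem in the following form.

\begin{thm}[{\cite{Kol86}, \cite[Theorem~6.3]{Fujino}}]\label{thm:torsionfree}
Let $\psi\colon V\to Y$ be a surjective morphism of projective varieties with $V$ smooth. Let $L$ be a divisor on $V$ such that $L\sim_\Q K_V+\Theta+\psi^*M$, where $M$ is a $\Q$-Cartier $\Q$-divisor on $Y$ and $\Theta$ is a $\Q$-divisor with simple normal crossing support and coefficients in $[0,1)$. Then $R^i\psi_*\cO_V(L)$ is torsion-free for all $i$.
\end{thm}

\begin{lem}\label{lem:key}
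Let $\varphi\colon X'\to Y$ be a contraction such that $X'$ is $\Q$-factorial and $-K_{X'}$ is $\varphi$-ample. Let $g\colon Y\to\PP^1$ be a surjective morphism, let $F$ be the fibre of $g\circ\varphi$ over a point $b$, and let $0<c<1$ be rational. Suppose that $Z\subset X'$ is a closed subset such that:
\begin{itemize}
\item $Z$ has a smooth open neighbourhood $\Omega$ with $\Nklt(\Omega,cF|_\Omega)=Z$; and
\item the restriction of $\varphi$ to $Z$ is finite.
\end{itemize}
Then $Z$ meets no positive-dimensional fibre of $\varphi$.
\end{lem}

\begin{proof}
Let $h\colon V\to X'$ be a log resolution of $(X',F)$, and set
\[
L=K_V-\lfloor c\,h^*F\rfloor,\qquad \omega=h_*\cO_V(K_V),\qquad \omega_c=h_*\cO_V(L),\qquad \cQ=\omega/\omega_c .
\]
The sheaf $\cQ$ is supported on $F$. Over $\Omega$ the sheaf $\omega$ is the canonical bundle and $\omega_c=\omega\otimes\cJ(cF)$, so the support of $\cQ$ meets $\Omega$ exactly in $Z$. Thus $Z$ is both open and closed in the support of $\cQ$, and we have a decomposition $\cQ=\cQ_Z\oplus\cQ'$ in which $\cQ_Z$ is supported on $Z$ and $\cQ'$ is supported away from $Z$.

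Write $\psi=\varphi\circ h$, and let $\Theta$ be the fractional part of $c\,h^*F$. Then
\[
L=K_V+\Theta+\psi^*(-c\,g^*b),
\]
so $R^1\psi_*\cO_V(L)$ is torsion-free by Theorem~\ref{thm:torsionfree}. The Leray spectral sequence embeds $R^1\varphi_*\omega_c$ in this sheaf, so $R^1\varphi_*\omega_c$ is torsion-free too. On the other hand $\varphi_*\cQ$ is a torsion sheaf, because it is supported on $g^{-1}(b)$. The second map in the exact sequence
\[
\varphi_*\omega\to\varphi_*\cQ\to R^1\varphi_*\omega_c
\]
therefore vanishes. It follows that $\varphi_*\omega\to\varphi_*\cQ_Z$ is surjective.

Suppose that $z\in Z$ lies on a positive-dimensional fibre of $\varphi$. Choose an affine open neighbourhood $Y^\circ$ of $\varphi(z)$, and set $X^\circ=\varphi^{-1}(Y^\circ)$. Since $\varphi|_Z$ is finite, $Z\cap X^\circ$ is affine. Hence $\cQ_Z$ has a section over $X^\circ$ with non-zero image in
\[
\cQ_Z\otimes\C(z)=\omega\otimes\C(z).
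\]
Lift this section to $\eta\in H^0(X^\circ,\omega)$. Then $\eta$ is a form of top degree that is regular on the smooth locus of $X^\circ$ and does not vanish at $z$. Its divisor is an effective canonical divisor on $X^\circ$ that avoids $z$.

The fibre of $\varphi$ through $z$ is connected and of positive dimension, so it contains an irreducible complete curve $\gamma$ through $z$. This curve is not contained in the divisor of $\eta$, and so $K_{X'}\cdot\gamma\geq 0$. This contradicts the $\varphi$-ampleness of $-K_{X'}$.
\end{proof}

\subsection{A minimal model program}

The next lemma is a relative version of the special Mori programs used in~\cite{Cas12}. We include the derivation from~\cite{BCHM}.

\begin{lem}\label{lem:mmp}
Let $f\colon X\to\PP^1$ be a Fano fibration with $\dim X\geq 2$, and let $E$ be a horizontal prime divisor. There is a sequence of divisorial contractions and flips over $\PP^1$
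\[
X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_r
\]
between $\Q$-factorial projective varieties, and for $0\leq i\leq r$ a contraction $\varphi_i\colon X_i\to Y_i$ over $\PP^1$ of an extremal ray $R_i$, such that:
\begin{enumerate}
\item for $i<r$, the map $X_i\dashrightarrow X_{i+1}$ is either $\varphi_i$ or its flip;
\item $\dim Y_r<\dim X_r$; and
\item $K_{X_i}\cdot R_i<0$ and $E_i\cdot R_i>0$ for all $i$, where $E_i$ is the strict transform of $E$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be a fibre. Choose $m\geq 0$ such that $A=-K_X+mF$ is ample, and a rational number $\epsilon>0$ such that $A-\epsilon E$ is ample. Choose general effective $\Q$-divisors $\Delta\sim_\Q A-\epsilon E$ and $C\sim_\Q A$ such that $(X,\Delta+C)$ is klt. Then $\Delta$ is big, $K_X+\Delta+C$ is ample, and
\begin{equation}\label{eq:classes}
K_X+\Delta\sim_\Q-\epsilon E+mF,\qquad C\sim_\Q-K_X+mF.
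\end{equation}
By~\cite[Corollary~1.4.2]{BCHM}, the $(K_X+\Delta)$-minimal model program over $\PP^1$ with scaling of $C$ can be run, and it terminates. The restriction of $E$ to a general fibre is effective and non-zero, so $K_X+\Delta$ is not pseudo-effective over $\PP^1$. The program therefore ends with a Mori fibre space. This gives (1) and (2).

Let $\Delta_i$ and $C_i$ be the pushforwards of $\Delta$ and $C$ to $X_i$. By the definition of scaling, there are numbers $\lambda_i>0$ with
\[
(K_{X_i}+\Delta_i)\cdot R_i<0,\qquad (K_{X_i}+\Delta_i+\lambda_iC_i)\cdot R_i=0 .
\]
In particular $C_i\cdot R_i>0$. The relations \eqref{eq:classes} push forward to $X_i$, and a fibre of $X_i\to\PP^1$ has degree zero on $R_i$. This proves (3).
\end{proof}

\begin{prop}\label{prop:meets}
Let $f\colon X\to\PP^1$ be a Fano fibration with $\dim X\geq 2$, let $F$ be a fibre, and let $0<c<1$ be rational. If $\Nklt(X,cF)$ is non-empty then it meets every horizontal prime divisor.
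\end{prop}

\begin{proof}
Suppose that $Z=\Nklt(X,cF)$ is non-empty and disjoint from a horizontal prime divisor $E$. Apply Lemma~\ref{lem:mmp} to $E$, and let $T_i\subset X_i$ be the union of the positive-dimensional fibres of $\varphi_i$. This is a closed subset, and $T_r=X_r$. For $i<r$ the map $X_i\dashrightarrow X_{i+1}$ restricts to an open immersion on the complement of $T_i$.

Follow $Z$ along the sequence, and let $k$ be the first index at which its image meets $T_k$. Such an index exists because $T_r=X_r$. By the choice of $k$, there is an open neighbourhood $\Omega$ of $Z$ in $X$ that is mapped isomorphically, over $\PP^1$, onto an open subset of $X_k$. We may take $\Omega$ disjoint from $E$, and we identify $Z$ and $\Omega$ with their images. Then $Z$ is closed in $X_k$, because it is projective, and it is disjoint from $E_k$.

Since $E_k\cdot R_k>0$, every curve contracted by $\varphi_k$ meets $E_k$. No such curve can lie in $Z$, so $\varphi_k|_Z$ is finite. Since $K_{X_k}\cdot R_k<0$, the divisor $-K_{X_k}$ is $\varphi_k$-ample. Lemma~\ref{lem:key} now shows that $Z$ is disjoint from $T_k$, contrary to the choice of $k$.
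\end{proof}

\section{Singularities of fibres}\label{sec:fibres}

We can now prove the first of our two main results.

\begin{thm}\label{thm:fibres}
Let $X$ be a Fano manifold and let $f\colon X\to\PP^1$ be a contraction. Then $(X,F)$ is log canonical for every fibre $F$ of $f$. In particular, every fibre is reduced and semi-log canonical.
\end{thm}

This is a special case of the following statement, in which $X$ need not be Fano.

\begin{thm}\label{thm:fibres_general}
Let $f\colon X\to\PP^1$ be a Fano fibration all of whose sections have positive degree. Then $(X,F)$ is log canonical for every fibre $F$ of $f$.
\end{thm}

\begin{proof}
If $\dim X=1$ then $f$ is an isomorphism, so assume that $\dim X\geq 2$. Proposition~\ref{prop:divisor} gives a horizontal prime divisor $E$ along which $f$ is smooth. For every rational $c$ with $0<c<1$, the locus $\Nklt(X,cF)$ is then disjoint from $E$, and hence is empty by Proposition~\ref{prop:meets}. Thus $(X,F)$ is log canonical.
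\end{proof}

\begin{rem}
Example~\ref{eg:cone} shows that the fibres in Theorem~\ref{thm:fibres} need not be klt. Example~\ref{eg:plane} shows that ``positive'' cannot be replaced by ``non-negative'' in Theorem~\ref{thm:fibres_general}. It also shows that a contraction of a Fano manifold onto $\PP^2$ can have non-reduced fibres along a divisor.
\end{rem}

\section{Images of Fano manifolds}\label{sec:images}

To pass from the fibres to the base we use the canonical bundle formula, as in~\cite{PS,FG}. The new input is that Theorem~\ref{thm:fibres} forces the discriminant to vanish.

\subsection{The canonical bundle formula}

Let $\pi\colon X\to Y$ be a contraction and let $(X,\Delta)$ be a klt pair with $\Delta$ an effective $\Q$-divisor. A prime divisor $N\subset Y$ is Cartier on the smooth locus of $Y$, so $\pi^*N$ makes sense over that locus. Set
\[
t_N=\sup\{t : (X,\Delta+t\pi^*N)\text{ is log canonical over the generic point of }N\}.
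\]
We have $t_N\leq 1$, so the \emph{discriminant} $B=\sum_N(1-t_N)N$ is effective.

\begin{thm}[{\cite[Theorem~0.2]{Ambro}}]\label{thm:cbf}
Suppose that $K_X+\Delta\sim_\Q\pi^*D$ for a $\Q$-Cartier $\Q$-divisor $D$ on $Y$. Then there are a projective birational morphism $\nu\colon Y'\to Y$ and a nef $\Q$-Cartier $\Q$-divisor $M'$ on $Y'$ such that
\[
D\sim_\Q K_Y+B+\nu_*M'.
\]
\end{thm}

\subsection{Vanishing of the discriminant}

\begin{prop}\label{prop:discriminant}
Let $X$ be a Fano manifold, let $\pi\colon X\to Y$ be a contraction, and let $N\subset Y$ be a prime divisor. Suppose that either
\begin{enumerate}
\item $N$ is contained in a fibre of a contraction $Y\to\PP^1$; or
\item $N$ dominates the target of a contraction $Y\to T$ with $\dim T=\dim Y-1$.
\end{enumerate}
Then $(X,\pi^*N)$ is log canonical over the generic point of $N$.
\end{prop}

\begin{proof}
In case (1), let $F$ be the fibre of $X\to Y\to\PP^1$ that contains $\pi^{-1}(N)$. Over the generic point of $N$ we have $\pi^*N\leq F$, so the statement follows from Theorem~\ref{thm:fibres}.

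In case (2), let $X_t$ and $Y_t$ be the fibres over a general point $t\in T$. Then $X_t$ is a Fano manifold, by adjunction. The singular locus of $Y$ has codimension at least two and so does not dominate $T$. Thus $Y_t$ is a smooth curve contained in the smooth locus of $Y$, and it meets $N$ transversally. The divisor $\pi^*N|_{X_t}$ is therefore a sum of distinct fibres of the contraction $X_t\to Y_t$. By Theorem~\ref{thm:fibres}, the pair $(X_t,\pi^*N|_{X_t})$ is log canonical.

Now take a log resolution $h\colon V\to X^\circ$ of $(X^\circ,\pi^*N)$, where $X^\circ$ is the preimage of the smooth locus of $Y$, and write $K_V+\Theta=h^*(K_{X^\circ}+\pi^*N)$. By generic smoothness, $h$ restricts to a log resolution $V_t\to X_t$, and
\[
K_{V_t}+\Theta|_{V_t}=h^*(K_{X_t}+\pi^*N|_{X_t}).
\]
A component of $\Theta$ that dominates $N$ also dominates $T$, and hence meets $V_t$. Its coefficient is therefore at most one, as required.
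\end{proof}

\subsection{Contractions onto surfaces}

\begin{thm}\label{thm:surfaces}
Let $X$ be a Fano manifold and let $\pi\colon X\to S$ be a contraction onto a surface. Suppose that $S$ is smooth, or that $S$ admits a non-constant morphism to a curve. Then $-K_S$ is ample.
\end{thm}

\begin{proof}
If $S$ is smooth then, being rationally connected, it is rational. So either $S=\PP^2$, and there is nothing to prove, or $S$ admits a non-constant morphism to a curve. Taking the Stein factorisation, we may assume in all cases that there is a contraction $S\to\PP^1$. The surface $S$ is of Fano type~\cite{PS,FG}, so it is $\Q$-factorial~\cite[Proposition~4.11]{KM}.

Fix an ample $\Q$-divisor $A$ on $S$ such that $-K_X-\pi^*A$ is ample. We will show that $-K_S-A$ is nef, which proves the theorem.

Let $N\subset S$ be an irreducible curve. It is either contained in a fibre of $S\to\PP^1$ or dominates $\PP^1$. In both cases Proposition~\ref{prop:discriminant} shows that $(X,\pi^*N)$ is log canonical over the generic point of $N$. Choose $m\geq 2$ such that $m(-K_X-\pi^*A)$ is a very ample divisor, let $G$ be a general member of its linear system, and set $\Delta=\frac1m G$. By Bertini's theorem, applied on a log resolution, $(X,\Delta)$ is klt and $(X,\Delta+\pi^*N)$ is log canonical over the generic point of $N$. Thus $N$ is not a component of the discriminant $B$ of $(X,\Delta)$, and so $B\cdot N\geq 0$.

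Since $K_X+\Delta\sim_\Q-\pi^*A$, Theorem~\ref{thm:cbf} gives
\[
-K_S-A\sim_\Q B+\nu_*M'
\]
with $M'$ nef. The divisor $\nu^*N$ is effective, so $\nu_*M'\cdot N=M'\cdot\nu^*N\geq 0$. Therefore $(-K_S-A)\cdot N\geq 0$.
\end{proof}

A del Pezzo surface $S$ is the image of the Fano manifold $S\times\PP^n$, so we obtain a classification.

\begin{cor}
A smooth projective surface is the image of a Fano manifold under a contraction if and only if it is a del Pezzo surface. In particular, no Fano manifold admits a contraction onto $\FF_k$ with $k\geq 2$. \qed
\end{cor}

Although $\FF_2$ does not occur, the surface obtained by contracting its negative section does.

\begin{eg}
Apply the construction of \S\ref{sec:double} to $M=\PP^n$, $n\geq 4$, with $s$ a general quadratic form and $y_1,y_2$ linear forms. Let $H$ be the hyperplane class. By \eqref{eq:ideals} the classes $2H-E$ and $2H-E-W$ are base point free, and
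\[
-K_X=(n-3)H+(2H-E)+(2H-E-W).
\]
As in Example~\ref{eg:plane}, $X$ is Fano. The sections $s,y_1^2,y_1y_2,y_2^2$ generate $\cO_X(2H-E-W)$, and they define a morphism from $X$ onto the quadric cone $\PP(1,1,2)$. The general fibre is birational to a quadric of dimension $n-2$, so this morphism is a contraction.
\end{eg}

\begin{rem}
If the image $S$ has Picard rank one then $-K_S$ is ample, because $S$ is of Fano type. The one case that Theorem~\ref{thm:surfaces} leaves open is therefore that of a singular surface of Picard rank at least two with no non-constant morphism to a curve. We do not know whether $-K_S$ must be ample in that case.
\end{rem}

\end{document}
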